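\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\bSh}{\overline{\operatorname{Sh}}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\et}{{\rm et}}
\newcommand{\eh}{{\rm eh}}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\pfend}{\hfill $\Box$\medskip}
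\newcommand{\step}[1]{\smallskip\noindent{\it Step #1}}

\begin{document}

\title{Higher Picard varieties of singular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, up to torsion and lattices, the cohomology of a smooth
commutative group scheme on a proper scheme over a field is an algebraic
group, in every degree and for arbitrary singularities. Over the integers
it has finite rank. For the multiplicative group we determine the affine
part and answer a question of Geisser.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\to k$ be a proper scheme over a field. The sheaf $R^1f_*\G_m$ is a
group scheme \cite{murre}, built from a finitely generated group, an abelian
variety, a torus and a unipotent group. For perfect $k$, Geisser
\cite{geisser} identified the last two pieces: the torus has cocharacter
group $H^1_\et(\bar X,\Z)$, and the unipotent group is detected by
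$\Pic(X[t])$. The higher groups $H^i(X,\G_m)$ are torsion if $X$ is regular,
but Grothendieck observed that $H^2$ of a normal surface need not be
\cite[1.4, 1.11]{brauer}. We prove that, once torsion is discarded, the
picture in degree one holds in all degrees and for all coefficients.
A \emph{lattice} on a scheme will mean a constructible \'etale sheaf of
$\Q$-vector spaces. Over a field, this is a finite-dimensional discrete
Galois module.

\begin{theorem}\label{field}
Let $f:X\to k$ be proper, and let $G$ be a smooth commutative group scheme
over $X$. For every $i$ there are a smooth connected commutative algebraic
group $P$ over $k$, lattices $L$ and $N$, and an exact sequence
$$0\to L\to P\otimes\Q\to R^if_*G\otimes\Q\to N\to 0$$
of \'etale sheaves on smooth $k$-schemes. In positive characteristic $P$ can
be taken semi-abelian, and $f$ need not be proper.
\end{theorem}

For $G=\G_m$ we write $P=P^i_X$ and call it the $i$-th Picard variety. The
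sheaf $P\otimes\Q$ is uniquely determined. There is an arithmetic
counterpart, which extends the rank statements in the theorems of Dirichlet
and Mordell--Weil to all degrees:

\begin{theorem}\label{rank}
Let $X$ be proper over $\Z$, or of finite type over a finite field, and let
$G$ be a smooth commutative group scheme over $X$. Then every $H^i(X,G)$ has
finite rank.
\end{theorem}

Both results come from an analogue of the coherence theorem for proper
morphisms. Let $\Sh(X)$ be the category of \'etale sheaves of $\Q$-vector
spaces on smooth $X$-schemes. Lattices define objects of $\Sh(X)$, and so do
commutative group schemes and coherent sheaves after tensoring with $\Q$.

\begin{theorem}\label{main}
For schemes of finite type over a field or over $\Z$, there are full
subcategories $\cA(X)\subseteq\Sh(X)$ with the following properties.

a) $\cA(X)$ is closed under kernels, cokernels and extensions. It contains
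the lattices, the coherent sheaves, and all smooth commutative group schemes.

b) If $f:Y\to X$ is proper, then $R^qf_*$ maps $\cA(Y)$ to $\cA(X)$. In
positive characteristic this holds for every $f$.

c) The bounded complexes with cohomology in $\cA(X)$ form the thick
subcategory generated by the lattices, the coherent sheaves, and the
complexes $Rg_*\G_m$ with $g:Y\to X$ proper and $Y$ regular.
\end{theorem}

In particular, the Picard functor of any proper morphism, flat or not, lies
in $\cA(X)$. To describe the affine part of $P^i_X$, put
$NH^i(X)=\ker\big(H^i(X[t],\G_m)\xrightarrow{t=0}H^i(X,\G_m)\big)$.

\begin{theorem}\label{affine}
a) For every $X$ the group $\Ext^i_X(\G_m,\G_m)$ has finite rank, and
$$H^i(X[t,t^{-1}],\G_m)_\Q\cong H^i(X,\G_m)_\Q\oplus NH^i(X)_\Q\oplus
NH^i(X)_\Q\oplus\Ext^i_X(\G_m,\G_m)_\Q.$$
In characteristic $p$, the group $NH^i(X)$ is $p$-primary torsion.

b) Let $X$ be proper over a perfect field $k$, and let $T^i_X$ and $U^i_X$ be
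the torus and the unipotent part of $P^i_X$. Then
$\Hom_{\bar k}(\G_m,T^i_X)_\Q\cong\Ext^i_{\bar X}(\G_m,\G_m)_\Q$ as Galois
modules. In characteristic $0$,
$NH^i(X)_\Q\cong\ker\big(U^i_X(k[t])\to U^i_X(k)\big)$.

c) For $X$ over a field and $i\le2$ we have
$\Ext^i_X(\G_m,\G_m)_\Q\cong H^i_\eh(X,\Q)$. For every $i\ge3$ there is a
normal complex projective hypersurface $X$ with $H^i_\eh(X,\Q)=\Q$ and
$\Ext^i_X(\G_m,\G_m)_\Q=0$.
\end{theorem}

Part a) extends Weibel's decomposition of $\Pic(X[t,t^{-1}])$ \cite{weibel}.
Part c) gives a negative answer to the question, raised in
\cite[\S2]{geisser}, whether $\Ext^i_{\bar X}(\G_m,\G_m)$ is
$H^i_\eh(\bar X,\Z)$.

Over a field, sheaves of the shape in Theorem \ref{field} are the $1$-motivic
sheaves of Barbieri-Viale and Kahn \cite{bvk}, who treated $\Pic$ of smooth
varieties; Bertapelle \cite{bertapelle} added unipotent parts. Pepin Lehalleur
\cite{pl} studied constructible $1$-motives over a base, and our reduction to
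tori and curves by alterations resembles his. Such motives govern cdh
cohomology; see \cite{bps} for the resulting groups in weight one. The
cohomology of $\G_m$ itself does not satisfy cdh descent, and it is not
homotopy invariant, even for normal schemes \cite{ayoub}. Elmanto and Morrow
\cite{em} identify it with motivic cohomology in degrees $i\le2$, and the
first half of Theorem \ref{affine}c) rests on this. Theorem \ref{affine}c)
also shows that no such identification holds in general. For Zariski local
class groups there are constructibility results in \cite{bgs}.

Our method does not control torsion. Thus it says nothing about the
finiteness of Brauer groups, and it does not see unipotent groups in
characteristic $p$.

\medskip

{\it Notation:} Schemes, including group schemes, are separated and of finite
type over a fixed field or over $\Z$. Cohomology is \'etale, and extension
groups of group schemes are taken on the fppf site (equivalently, on the big
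\'etale site). We omit $\otimes\Q$ for objects of $\Sh(X)$. A \emph{test ring}
is a strict henselization of a smooth $X$-scheme at a point; exactness can be
checked on test rings. For $X$ over $k$ we put $\bar X=X\times_k\bar k$.

\section{Lattices}

On a regular scheme, $H^q(-,\G_m)$ is torsion for $q\ge2$ \cite[1.4]{brauer},
and generic sections of abelian schemes extend \cite[8.4/6]{blr}. Every
integral scheme has a regular alteration \cite[4.1, 8.2]{dejong}. Direct image
under a finite morphism is exact. For a closed subscheme $W\subseteq X$, it
identifies $\Sh(W)$ with a full subcategory of $\Sh(X)$ closed under
subquotients, because smooth schemes and their morphisms lift \'etale locally.

If $W$ is integral with generic point $\eta=\Spec K$, the generic fibre
functor $F\mapsto F_K$ on $\Sh(W)$ is exact, with right adjoint
$\eta_*F(S)=F(S_K)$. If $F$ is a lattice or an abelian variety over $K$, then
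$F(S_K)$ depends only on the generic points of $S_K$. Hence
\begin{equation}\label{acyc}
H^q(S,\eta_*F)=0\qquad\text{for }q>0.
\end{equation}

\begin{lemma}\label{lat}
The lattices form a Serre subcategory of $\Sh(X)$, and $\eta_*$ preserves
lattices. If $L$ is a lattice, then for every morphism $f$ the complex $Rf_*L$
is bounded and has lattices as cohomology. Moreover $R\Gamma(S,L)$ is
finite-dimensional, and does not change if $S$ is replaced by $S\times\A^1$ or
$S\times\G_m$.
\end{lemma}

\pf
Smooth morphisms have \'etale local sections, so a subsheaf of a sheaf pulled
back from $X_\et$ is again pulled back. Quotients and extensions are pulled
back by exactness, and constructibility passes to all three.

Let $K'$ be a finitely generated extension of $K$, and $u:\Spec K'\to X$. Then
$Ru_*\Q=\nu_*\Q$, where $\nu$ is the normalization of $W$ in $K'$. This is a
lattice because $\nu$ is finite. The sheaves $\eta_*L$, and their derived
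direct images, are summands of sheaves of this form, so they have the stated
properties. Any lattice maps to a finite sum of sheaves $\eta_*L$ with kernel
and cokernel of smaller support, and we conclude by induction.
\pfend

We write $\bSh(X)$ for the quotient of $\Sh(X)$ by the lattices.

\begin{lemma}\label{alt}
Let $g:Y\to X$ be a morphism with $Y$ regular and integral, and let
$Y_0\subseteq Y$ be dense and open.

a) The cone of $Rg_*\G_m\to R(g|_{Y_0})_*\G_m$ has lattices as cohomology.

b) Let $h:Y'\to X$ be a regular alteration of a compactification of $g$, and
$Y_0'$ the preimage of $Y_0$. For small $Y_0$, the complex
$R(g|_{Y_0})_*\G_m$ is a summand of $R(h|_{Y_0'})_*\G_m$.
\end{lemma}

\pf
For $j:Y_0\to Y$ we have $Rj_*\G_m=j_*\G_m$, and $j_*\G_m/\G_m$ is the lattice
of divisors supported on the complement. This gives a). For b), make
$Y_0'\to Y_0$ finite and flat, and use the norm.
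\pfend

\begin{lemma}\label{isog}
Let $P$ be a commutative group scheme over a field $K$. There is an extension
$P'$ of an abelian variety by $T\times\G_a^r$, with $T$ a torus and $r=0$ in
positive characteristic, and there are homomorphisms $P\rightleftarrows P'$
whose composites are multiplication by a positive integer.
\end{lemma}

\pf
We can assume $P$ connected. In characteristic $0$ use Chevalley's theorem. In
characteristic $p$, pass to the perfect closure and divide by a Frobenius
kernel and then by the unipotent part. This gives a semi-abelian quotient by a
subgroup scheme killed by a power of $p$. It is defined over some $K^{1/p^n}$,
so $P^{(p^n)}$ has such a quotient over $K$. Frobenius and Verschiebung
connect $P$ with $P^{(p^n)}$.
\pfend

The Breen--Deligne resolution \cite[Thm.\ 4.5]{scholze} resolves a commutative
group $G$ functorially by finite sums of sheaves $\Z[G^n]$. For smooth $G$ and
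$H$, it shows that $\Ext^i_X(G,H)_\Q$ can be computed in $\Sh(X)$, and that
the same comparison holds for the integral \'etale sheaves on smooth
$X$-schemes. To compute, we use a weight argument in the manner of Breen. The
homology sheaves of $\Q[BG]$, for $BG$ the bar construction, are the exterior
powers $\Lambda^q(G\otimes\Q)$, and multiplication by $2$ on $G$ acts on them
as $2^q$. So for a bounded complex $M$,
\begin{equation}\label{bar}
\Ext^i_{\Sh(X)}(G,M)=\ker\big([2]^*-2\ \big|\ H^{i+1}(BG,M)\big).
\end{equation}

\begin{lemma}\label{hom}
a) Let $P,P'$ be smooth connected commutative groups over a field $K$. Then
$\RHom(P,L)=0$ for every lattice $L$. Morphisms from $P$ are the same in
$\Sh(K)$ and in $\bSh(K)$, and those to $P'$ form the group
$\Hom_K(P,P')_\Q$.

b) Let $\cM,\cM'$ be coherent on $X$. Morphisms from $\cM$ are the same in
$\Sh(X)$ and in $\bSh(X)$. Those to an $\A^1$-invariant sheaf vanish, and
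those to $\cM'$ form the group $\Hom_{\O_X}(\cM,\cM')_\Q$.
\end{lemma}

\pf
a) We have $R\Gamma(P^n,L)=L(K)$, so \eqref{bar} gives the vanishing. This
implies the second assertion, and the third is Yoneda's lemma.

b) Scalar multiplication is an $\A^1$-homotopy from $0$ to the identity of
$\cM$. Hence $\RHom(\cM,L)=0$ by Lemma \ref{lat}, and there are no non-zero
maps to $\A^1$-invariant sheaves. If $\phi:\cM\to\cM'$ is a morphism and $m$ a
section, then $\phi(tm)$ is a polynomial in $t$ which doubles under
$t\mapsto2t$. So it equals $t\phi(m)$, and $\phi$ is linear.
\pfend

\section{Line bundles close to the identity}

Let $g:Y\to X$ be proper and $F=R^1g_*\G_m$. For an ideal $I\subseteq\O_X$,
let $Y_I\subseteq Y$ be defined by $I\O_Y$, and put
$$F_I=R^1g_*\G_{m,Y_I},\qquad F(I)=\ker(F\to F_I).$$
We define $F(I)$ in the same way if $F$ is $\pi_*\G_m$ for a finite morphism
$\pi$, or a smooth group scheme. The following condition says that sections
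close to zero move in one algebraic family.

\begin{itemize}
\item[(C)] For every $n\ge1$ there are, locally on $X$, an integer $b$, a
smooth $X$-scheme $S$ and $\xi\in F(I^n)(S)$ with the following property. For
all $l\ge1$ and all test rings $R$ with $IR\ne R$, every element of
$F(I^{l+b})(R)$ is a rational multiple of $\sigma_1^*\xi-\sigma_0^*\xi$, for
two points $\sigma_0,\sigma_1\in S(R)$ which agree modulo $I^l$.
\end{itemize}

For $F=\pi_*\G_m$, take $b=n$ and $\xi=1+\sum t_jc_j$, where the $c_j$
generate $I^n\pi_*\O$, and let $S\subseteq\A^r_X$ be the open set over which
$\xi$ is a unit. Similarly (C) holds for $\G_a$. For Picard functors we use
successive approximation, in the tradition of \cite{artin,elkik}.

\begin{proposition}\label{newton}
Suppose that the fibres of $g$ outside $V(I)$ have dimension at most one, and
let $F=R^1g_*\G_m$.

a) For every $n$ and all large $m$, the sheaves $F$ and $F_{I^m}$ have the
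same image in $F_{I^n}$.

b) Condition {\rm(C)} holds.

c) If $g$ is finite outside $V(I)$, then $F(I^n)=0$ for large $n$.
\end{proposition}

\pf
We argue with integral Picard groups. We can assume $X=\Spec\Lambda$, and it
suffices to consider test rings with $IR\ne R$. These satisfy Artin
approximation \cite{popescu}, so in a) and c) we may replace $R$ by its
completion $\hat R$.

Write $Y_m=Y_{I^m}$ and $H^q(m)=H^q(Y,I^m\O_Y)$. The module $\bigoplus_mH^q(m)$
is finitely generated over the Rees algebra \cite[3.3.2]{ega}. So there is
$m_0$ such that
\begin{equation}\label{rees}
I^l\otimes H^q(m)\to H^q(l+m)\ \text{ is surjective for }m\ge m_0,\ l\ge0.
\end{equation}
For $q\ge2$ the module $H^q(m_0)$ is supported on $V(I)$, hence killed by some
$I^a$. By \eqref{rees}, all $H^q(m)$ with $m\ge m_0$ are killed by $I^a$, and
the transition maps $H^q(m+a)\to H^q(m)$ vanish. In case c) this holds for
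$q=1$ too. We enlarge $m_0$ so that $m_0>a$. The long exact sequences now
give, for $m'\ge m\ge m_0$:

\begin{itemize}
\item[(i)] For $q\ge1$, the image of $H^q(I^m/I^{m'+a})$ in $H^q(I^m/I^{m'})$
lifts to $H^q(m)$.
\item[(ii)] The map $H^q(I^{m+a}/I^{2m+a})\to H^q(I^m/I^{2m})$ vanishes for
$q=2$, and in case c) also for $q=1$.
\end{itemize}

Here $I^m$ stands for $I^m\O_Y$. All of this persists after flat base change
to a Noetherian $I$-adically complete $\Lambda$-algebra, and we work over such
a ring.

a) Let $\mathcal L$ be a line bundle on $Y_{m+a}$, with $m\ge m_0$. The
obstruction to extending $\mathcal L|_{Y_m}$ to $Y_{2m}$ is in the image of
the map (ii), so it vanishes. Since $2m\ge m+1+a$, we can repeat with $m+1$ in
place of $m$. This produces a formal line bundle, which is algebraic by the
existence theorem. Thus
\begin{equation}\label{lift}
\text{every line bundle on $Y_{m+a}$ agrees on $Y_m$ with a line bundle on $Y$.}
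\end{equation}

c) In the same way, (ii) for $q=1$ shows that a trivialization on $Y_{m+a}$
agrees on $Y_m$ with a formal, and hence algebraic, trivialization.

b) Take $b\ge\max(n,m_0)$. Fix a finite affine covering of $Y$, and \v Cech
cocycles $e_1,\dots,e_r$ which generate $H^1(b)$. Let $\Lambda'$ be the
$I$-adic completion of $\Lambda[t_1,\dots,t_r]$. The cochain $1+\sum t_je_j$
is a multiplicative cocycle modulo $I^{2b}$. By \eqref{lift} there is a line
bundle $\xi$ on $Y_{\Lambda'}$ whose formal completion is given by a cocycle
$$c(t)\equiv1+\sum t_je_j\pmod{I^{2b-a}}.$$
We can substitute any $\tau\in\hat R^r$ for $t$. If $\delta\in(I^l\hat R)^r$,
then $2b-a>b$ implies
\begin{equation}\label{est}
c(\tau+\delta)\,c(\tau)^{-1}\equiv1+\sum\delta_je_j\pmod{I^{l+b+1}}.
\end{equation}

Let $u$ be a formal multiplicative cocycle over $\hat R$ with $u\equiv1$
modulo $I^{l+b}$. Then $u-1$ is an additive cocycle modulo $I^{2(l+b)}$. By
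(i) and \eqref{rees}, there are $\delta\in(I^l\hat R)^r$ and a $0$-cochain
$v\equiv1$ modulo $I^{l+b}$ such that
$u\equiv(1+\sum\delta_je_j)\,\partial v$ modulo $I^{l+b+1}$. Replace
$(\tau,u)$ by
$$\big(\tau+\delta,\ u\,c(\tau)\,c(\tau+\delta)^{-1}(\partial v)^{-1}\big).$$
This preserves the class of $u\,c(\tau)$, and by \eqref{est} it increases $l$
by one. Start with $\tau=0$ and with $u$ representing a given
$x\in\Pic(Y_R)$ which is trivial on $Y_{l+b}$. The process converges, and
gives $\tau\in(I^l\hat R)^r$ with $x=\xi(\tau)-\xi(0)$ in $\Pic(Y_{\hat R})$.

The map $\Lambda\to\Lambda'$ is regular. By \cite{popescu}, the bundle $\xi$
and its trivialization modulo $I^b$ descend to a smooth $\Lambda$-scheme $S$,
independent of $l$, $R$ and $x$. The vectors $0$ and $\tau$ give points of
$S(\hat R)$ with the properties required in (C). Artin approximation gives
such points in $S(R)$.
\pfend

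\section{The d\'evissage}

Let $W\subseteq X$ be an integral closed subscheme with generic point
$\eta=\Spec K$. For an abelian variety $A$ over $K$ put $E(A)=\eta_*A$. For a
torus $T$, choose a regular dense open $j:U\to W$ over which $T$ extends to a
torus split by a finite \'etale covering, and put $E(T)=j_*T$. If
$T=R_{K'/K}\G_m$ and $\pi:W'\to W$ is the normalization in $K'$, then
$E(T)/\pi_*\G_m$ is a lattice of divisors. Up to isogeny, every torus is a
factor of a product of such tori. So in $\bSh(X)$ the object $E(T)$ is
independent of $U$ and functorial in $T$.

We define subcategories $\cA_d(X)$ inductively. Let $\cA_{-1}(X)$ consist of
the lattices. An object of $\bSh(X)$ is \emph{elementary of dimension $d$} if,
for some $W$ of dimension $d$, it is isomorphic to

\begin{itemize}
\item[(1)] a non-zero ideal of $\O_W$, or
\item[(2)] a subobject $V\subseteq E(P)$ with $E(P)/V\in\cA_{d-1}(X)$, where
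$P$ is a simple torus or a simple abelian variety over $K$.
\end{itemize}

A sheaf lies in $\cA_d(X)$ if its image in $\bSh(X)$ is a finite successive
extension of elementary objects of dimension at most $d$. We use the same name
for the image of $\cA_d(X)$ in $\bSh(X)$, and put $\cA(X)=\bigcup_d\cA_d(X)$.
Coherent sheaves with support of dimension at most $d$ lie in $\cA_d(X)$.

Let $\cD_d(X)$ be the thick subcategory of the derived category generated by
the lattices, by these coherent sheaves, and by the complexes $Rg_*\G_m$ with
$g:Y\to X$ proper, $Y$ regular and $\dim g(Y)\le d$. For proper $f:X'\to X$ it
is clear on generators that
\begin{equation}\label{push}
Rf_*\cD_d(X')\subseteq\cD_e(X),\qquad e=\min(d,\dim f(X')).
\end{equation}

\begin{proposition}\label{dev}
For every $d\ge-1$ and every $X$:

a) $\cA_d(X)$ is closed under kernels, cokernels and extensions.

b) $\cD_d(X)$ consists of the bounded complexes with cohomology in $\cA_d(X)$.

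c) If $\dim X\le d$, then $\G_m\in\cD_d(X)$.
\end{proposition}

\pf
For $d=-1$ this is Lemma \ref{lat}. Let $d\ge0$, and assume all three
statements for $d-1$ and all schemes.

\step{1: Proof of c).}
Let $h:Y\to X$ be proper and generically finite onto its image, with $Y$
regular and integral of dimension at most $d$. Put $F=R^1h_*\G_m$. Choose $I$
such that $h$ is finite outside $V(I)$ and $h(Y)\not\subseteq V(I)$. The
schemes $Y_{I^n}$ have dimension less than $d$, so $F_{I^n}\in\cA_{d-1}$ by
induction and \eqref{push}. By Proposition \ref{newton}a),c), the sheaf $F$ is
the image of a map $F_{I^m}\to F_{I^n}$. Hence $F\in\cA_{d-1}$. Since
$Rh_*\G_m$ has cohomology only in degrees $0$ and $1$, we get
$h_*\G_m\in\cD_d$.

Let $\pi:W'\to X$ be finite, with $W'$ normal and integral of dimension at
most $d$. Apply the above to a regular alteration of $W'$. The norm from the
Stein factorization shows that $\pi_*\G_m$ is a summand of $h_*\G_m$, so
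$\pi_*\G_m\in\cD_d$. Moreover, Lemma \ref{alt} gives
\begin{equation}\label{cl}
R^1(\pi|_{U'})_*\G_m\in\cA_{d-1}\qquad
\text{for $U'\subseteq W'$ regular, dense and open.}
\end{equation}

Now let $\dim X\le d$. Dividing by an ideal of square zero changes $\G_m$ by a
coherent sheaf, so we can assume $X$ reduced. Let $\nu:X'\to X$ be the
normalization, and $Z\subseteq X$, $Z'\subseteq X'$ the conductor subschemes.
Then c) follows from the exact sequence
\begin{equation}\label{cond}
0\to\G_{m,X}\to\nu_*\G_{m,X'}\oplus\G_{m,Z}\to\nu_*\G_{m,Z'}\to0.
\end{equation}

\step{2: The generators.}
Let $g:Y\to X$ be proper with $Y$ regular and integral, and let $W=g(Y)$ have
dimension $d$. Let $Y\to W'\xrightarrow{\pi}W$ be the Stein factorization.
Then $g_*\G_m=\pi_*\G_m$. Purely inseparable extensions do not change
$\G_m\otimes\Q$, so in $\bSh(X)$ this sheaf is $E(T)$ for a torus $T$.

Put $F=R^1g_*\G_m$. Then $F_K$ is given by the Picard scheme of $Y_K$, whose
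component group is finitely generated \cite[XIII 5.1]{sga6}. The identity
component is isomorphic in $\Sh(K)$ to an abelian variety $A$. In
characteristic $0$ this holds because $Y_K$ is geometrically normal. In
characteristic $p$ we use Lemma \ref{isog}. There is no torus by
\cite[Thm.\ 1]{geisser}, since $Y_{\bar K}$ is universally homeomorphic to a
normal scheme, so that $H^1(Y_{\bar K},\Z)=0$. Hence $\eta_*F_K$ is an
extension of a lattice by $E(A)$. We claim that
\begin{equation}\label{gen}
F\to\eta_*F_K\ \text{ is surjective, with kernel in }\cA_{d-1}.
\end{equation}

We can assume $X=W$. Let $R$ be a test ring and $R'=R\otimes\O_{W'}$. The
schemes $Y_R$ and $\Spec R'_K$ are regular. Hence $\Pic(Y_R)\to\Pic(Y_{R_K})$
is surjective, and by the Leray sequence $\Pic(Y_{R_K})_\Q\to F_K(R_K)$ is
surjective with kernel $\Pic(R'_K)_\Q$. This proves surjectivity.

Choose a dense open $j:U\to W$ such that $U'=\pi^{-1}U$ is regular and
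$Y_U\to U'$ is flat with geometrically irreducible fibres. For $R$ over $U$,
the ring $R'$ is a product of regular local rings, so $\Pic(R'_K)=0$. A prime
divisor of $Y_R$ which misses $Y_{R_K}$ lies over a height one prime of $R'$,
and a multiple of it is the divisor of a generator of that prime. So
$F\to\eta_*F_K$ is an isomorphism over $U$. Apply $Rj_*$ to the truncation
triangle of $Rg_*\G_m|_U$. By \eqref{acyc} and Lemma \ref{alt}a), we obtain an
exact sequence in $\bSh(X)$
$$0\to R^1(\pi|_{U'})_*\G_m\to F\to\eta_*F_K\to0.$$
Now \eqref{cl} proves \eqref{gen}. In particular, the cohomology of
$Rg_*\G_m$ lies in $\cA_d$.

Every simple abelian variety $A_0$ over $K$ is an isogeny factor of such an
$A$, with $Y_K$ a curve. Indeed, take an integral curve in the dual of $A_0$,
and let $Y$ be a regular alteration of a projective model of this curve over
$W$. Then pull-back of line bundles is a non-zero homomorphism $A_0\to A$.

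\step{3: Maps to smaller supports.}
We show that if $V$ is elementary of dimension $d$ and $B\in\cA_{d-1}$, then
every $\phi:V\to B$ in $\bSh(X)$ has image in $\cA_{d-1}$ and elementary
kernel. For $V$ of type (1), filter $B$ by elementary objects. By Lemma
\ref{hom}b), a map from an ideal to a piece of type (2) vanishes, and a map to
a piece of type (1) is linear. So the successive kernels are non-zero ideals,
and we are done.

Let $V\subseteq E(P)$ be of type (2). There is an epimorphism $F\to E(P)$ in
$\bSh(X)$, where $F=\pi_*\G_m$ if $P$ is a torus, and $F=R^1g_*\G_m$ with
$Y_K$ a curve otherwise. Call an ideal $I\subseteq\O_X$ \emph{admissible} if
$W\not\subseteq V(I)$ and, in the second case, the fibres of $g$ outside
$V(I)$ have dimension at most one. For admissible $I$, condition (C) holds,
and
\begin{equation}\label{open}
F/F(I)\in\cA_{d-1}.
\end{equation}
For $F=\pi_*\G_m$ this is the induction hypothesis. In the second case
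$\dim Y_{I^n}\le d$, and the image of $Y_{I^n}$ in $X$ has dimension less than
$d$. So $F_{I^n}\in\cA_{d-1}$ by Step 1 and \eqref{push}, and \eqref{open}
follows from Proposition \ref{newton}a).

We claim that any morphism $\psi:F(I)\to B$ in $\bSh(X)$ vanishes on $F(I')$
for some admissible $I'\subseteq I$. We can assume that $B$ is elementary,
belonging to a subscheme $W_1$ of dimension less than $d$. After multiplying
$I$ by the ideal of $W_1$, we have $W_1\subseteq V(I)$. Represent $\psi$ by a
map of sheaves $F'\to B'$, where $F'\subseteq F(I)$ has a lattice $L$ as
quotient, and $B'\in\Sh(W_1)$.

If $IR\ne R$, two points of $S(R)$ which agree modulo $I$ induce the same map
on sections of $L$, and the same map on sections of $B'$. By (C) with $n=l=1$,
there is $N$ with $F(I^N)(R)\subseteq F'(R)$ for all such $R$. Apply (C) again,
with $n=N$ and $l=1$. The resulting section $\xi$ lies in $F'$ on a
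neighbourhood of the fibre of $S$ over $V(I)$. So $\psi(\xi)$ is defined
there, and $\sigma_1^*\psi(\xi)=\sigma_0^*\psi(\xi)$. Thus $\psi$ kills
$F(I^{N'})(R)$ for some $N'$. If $IR=R$, then $B'(R)=0$. Hence $\psi$ kills
$F'\cap F(I^{N'})$, and the claim follows.

Let $\tilde V\subseteq F$ be the preimage of $V$. Apply the claim to
$F\to E(P)/V$, and then to $\tilde V\to B$. We find $F(I)\subseteq\tilde V$ on
which $\phi$ vanishes. By \eqref{open}, the object
$\tilde V/F(I)=\ker\big(F/F(I)\to E(P)/V\big)$ lies in $\cA_{d-1}$. So does
its image in $B$, which is the image of $\phi$. Finally $E(P)/\ker\phi$ is an
extension of $E(P)/V$ by this image, so $\ker\phi$ is elementary.

\step{4: Proof of a).}
We work in $\bSh(X)$. Let $V'$ be elementary of dimension $d$, belonging to
$W'$. A subobject of $V'$ with zero generic fibre is zero. Indeed, it is
represented by a subsheaf $F$ of some $\eta_*P$ with $F_K$ a lattice, and $F$
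is contained in the lattice $\eta_*F_K$. Hence there is no non-zero map to
$V'$ from an object of $\cA_{d-1}$, or from an elementary object of dimension
$d$ which belongs to another subscheme.

Let $\phi:V\to V'$ be non-zero, with both objects belonging to the same
subscheme. Its generic fibre is non-zero, so $V$ and $V'$ are of the same type
by Lemma \ref{hom}a). For type (1), $\phi$ is linear, hence injective with
cokernel in $\cA_{d-1}$. For type (2), the generic fibre is a rational
isogeny $P\to P'$. It induces an isomorphism $E(P)\to E(P')$, and $\phi$ is
its restriction because the difference has zero generic fibre. So $\phi$ is
injective, and its cokernel $\ker\big(E(P')/\phi V\to E(P')/V'\big)$ lies in
$\cA_{d-1}$.

Let $\mathcal C$ consist of $\cA_{d-1}$ and the elementary objects of
dimension $d$. Together with Step 3, we have shown that kernels and cokernels
of maps between objects of $\mathcal C$ lie in $\mathcal C$. Now let
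$\phi:F\to F'$ be a map between successive extensions of $m$ and $n$ objects
of $\mathcal C$. We claim that $\ker\phi$ and $\operatorname{coker}\phi$ are
successive extensions of at most $m$ and $n$ such objects. For $m>1$, take the
first step $F_1\subset F$, and apply induction on $m$ to $\phi|_{F_1}$ and to
$F/F_1\to\operatorname{coker}(\phi|_{F_1})$. For $m=1$, use the dual argument
and induction on $n$. This proves a).

\step{5: Proof of b).}
By a) and Step 2, objects of $\cD_d$ have cohomology in $\cA_d$. Conversely,
since $\cD_d$ contains the lattices and $\cA_{d-1}$, it suffices to show that
it contains the sheaves $E(P)$. For tori this follows from Step 1. In the
situation of Step 2, both $Rg_*\G_m$ and $g_*\G_m$ lie in $\cD_d$. Hence so
does $R^1g_*\G_m$, and by \eqref{gen} so do $E(A)$ and its summand $E(A_0)$.
\pfend

\noindent{\it Remark.} For normal $X$ with regular locus $j:U\to X$, the
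stalks of $R^1j_*\G_m$ are the class groups of the test rings. By \eqref{cl},
this sheaf of local class groups lies in $\cA(X)$.

\section{Smooth group schemes}

We compare a smooth group scheme with the sheaves above by looking at sections
close to the identity. The next lemma shows that closeness does not depend on
the model.

\begin{lemma}\label{close}
Let $X$ be integral, $I$ a non-zero ideal, and $U=X\setminus V(I)$. Let $Q,Q'$
be $X$-schemes, $\Delta\subseteq Q$ a closed subscheme, and $e$ a section of
$Q'$. Let $\theta$ be an $X$-morphism to $Q'$, defined on an open
neighbourhood of $\Delta_U$ in $Q_U$ and equal to $e$ on $\Delta_U$. For every
$n$ there is $l$ with the following property. If $R$ is a test ring with
$IR\ne R$, and $x\in Q(R)$ factors through $\Delta$ modulo $I^l$, then
$\theta\circ x$ is defined over $U$ and extends to a point of $Q'(R)$ which is
congruent to $e$ modulo $I^n$.
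\end{lemma}

\pf
Working locally, we can assume that $X$ and $Q$ are affine and that $Q'$ is
closed in $\A^r_X$, with $e=0$. Let $s$ be one of finitely many generators of
$I$. There is a function $\psi$ on $Q$, equal to some $s^a$ on $\Delta$, such
that $\theta$ is defined where $s\psi$ is invertible. There its coordinates
are $\chi_j/(s\psi)^c$, with $\chi_j$ vanishing on $\Delta$.

Let $O$ be a local ring of the blow-up of $IR$, at a point of the closed fibre
where $s$ generates $I$. For $l>a$, the element $\psi(x)$ is $s^a$ times a
unit of $O$, and $\chi_j(x)\in s^lO$. The spectra of these local rings cover
the blow-up. So $\theta\circ x$ is defined over $U$, and its coordinates are
sections of $I^{l-c'}\O$ on the blow-up, for a constant $c'$. For large $l$
these sections lie in $I^{l-c'}R$. The bound is independent of $R$ by flat
base change.
\pfend

\pf (Theorem \ref{main})
Proposition \ref{dev} and \eqref{push} give c), the first half of a), and b)
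for proper $f$. In positive characteristic coherent sheaves vanish in
$\Sh(X)$, and Lemmas \ref{lat} and \ref{alt} show that an arbitrary $Rf_*$
maps the remaining generators into $\bigcup_d\cD_d(X)$.

It remains to show that a smooth commutative group scheme $G$ lies in
$\cA(X)$. We use induction on $\dim X$. By smoothness, an ideal $J$ of square
zero changes $G$ by the coherent sheaf $\operatorname{Lie}G\otimes J$, and
\eqref{cond} is exact with $G$ in place of $\G_m$. So we can assume that $X$
is normal and integral, with function field $K$.

Apply Lemma \ref{isog} to $G_K$, and let $G'$ be the resulting extension of
$A$ by $T\times\G_a^r$. If $m$ is the degree of a splitting field of $T$, then
$m$ times the torsor $G'\to A$ is Zariski locally trivial. Hence
$[m]:A\to A$ lifts near the origin to a morphism $\sigma$ into $G'$ with
$\sigma(0)=0$. We spread all these data out over a small regular dense open
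$j:U\to X$. This gives a filtration $G_1\subseteq G_2\subseteq G_3=G$ and maps
$$\phi_3:G_3\to E_3=E(A),\qquad \phi_2:G_2\to E_2=E(T),\qquad
\phi_1:G_1\to E_1=j_*\G_a^r,$$
with $\ker\phi_i=G_{i-1}$ and $G_0=0$.

Choose maps $F_i\to E_i$ as follows. Let $F_1=\G_a^r$. Let $F_2$ be a sum of
sheaves $\pi_*\G_m$ whose generic fibre has $T$ as an isogeny factor. Let
$F_3$ be a sum of sheaves, one for each simple factor of $A$, each the
preimage of the abelian part under the surjection \eqref{gen} for a suitable
family of curves. Then $F_3\to E_3$ is surjective. After shrinking $U$, its
complement is defined by an admissible ideal $I$. Put
$G_i(n)=G_i\cap G(I^n)$. Let $E_i(n)\subseteq E_i$ be the image of the
subsheaf of $F_i$ of sections trivial modulo $I^n$. By \eqref{open},
$E_i(n)\in\cA(X)$.

We claim that the filtrations $\phi_iG_i(n)$ and $E_i(n)$ are cofinal in each
other. Over $U$ both equal $E_i$, so we only consider test rings with
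$IR\ne R$.

First, $\phi_iG_i(n)$ contains $E_i(N)$ for large $N$. Take $S$ and $\xi$ as
in (C), for one summand of $F_i$. Put $Q=S\times_XS$, with diagonal $\Delta$.
Near $\Delta_U$, a multiple of the image of $p_2^*\xi-p_1^*\xi$ is given by a
morphism to $\G_a^r$, $T$ or $A$ which vanishes on $\Delta_U$. For $A$, note
that this section lies in the abelian part on the components of $Q_K$ meeting
the diagonal, and extends over $U$ because $Q_U$ is regular. Compose with the
inclusion into $G'$, or with $\sigma$, and then with $G'\to G_U$. Lemma
\ref{close} shows that the resulting morphism sends $(\sigma_0,\sigma_1)$ into
$G_i(n)$ if $\sigma_0\equiv\sigma_1$ modulo a high power of $I$. The assertion
now follows from (C).

Second, $E_i(n)$ contains $\phi_iG_i(N)$ for large $N$. For $i=1,2$, apply
Lemma \ref{close} to the closure $Q\subseteq G$ of $\ker(G_U\to A)$, with
$\Delta$ the zero section. For $i=1$ let $\theta$ be the projection to
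$\G_a^r$. For $i=2$, map $T$ to the generic fibre of $F_2$ by a splitting up
to isogeny, subtract $1$, and take coordinates in a basis of $\pi_*\O$ over
$U$; here we have taken $U$ small enough for such a basis to exist. For $i=3$,
lift the image of the tautological section of $G$ to a section $\xi$ of $F_3$
over the strict henselization of $G$ at a point of the zero section. If
$x\in G(R)$ is trivial modulo $I^n$, then so is $x^*\xi-0^*\xi$, and this
element maps to $\phi_3(x)$. The claim is proved.

Consider only $n$ so large that $\phi_iG_i(n)\subseteq E_i(1)$ for all $i$. By
induction, $G/G(I^n)=G_{V(I^n)}$ lies in $\cA(X)$. So for $i=3$, all the
quotients $G_i(n)/G_i(n')$ lie in $\cA(X)$. Suppose that this is known for
some $i$. Choose $N$ and $n'$ with
$$\phi_iG_i(n')\subseteq E_i(N)\subseteq\phi_iG_i(n).$$
Then $\phi_iG_i(n)/E_i(N)$ is the image of $G_i(n)/G_i(n')\to E_i(1)/E_i(N)$.
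Hence $\phi_iG_i(n)\in\cA(X)$. It follows that, for any $n'\ge n$,
$$G_{i-1}(n)/G_{i-1}(n')=\ker\big(G_i(n)/G_i(n')\to
\phi_iG_i(n)/\phi_iG_i(n')\big)$$
lies in $\cA(X)$, and we can descend to $i-1$. Thus $G(I^n)$, which is a
successive extension of the three sheaves $\phi_iG_i(n)$, lies in $\cA(X)$.
Hence so does $G$.
\pfend

\section{The algebraic part}

\pf (Theorem \ref{field})
By Theorem \ref{main}, $R^if_*G\in\cA(k)$. By Lemma \ref{hom}a), it suffices
to show that every $F\in\cA(k)$ is isomorphic in $\bSh(k)$ to a smooth
connected commutative group. That lemma also gives the uniqueness of
$P\otimes\Q$. The elementary objects are tori, abelian varieties and, in
characteristic $0$, the group $\G_a$. So we only have to treat an extension
$0\to P'\to F\to P''\to0$ in $\bSh(k)$ of two such groups.

The map $P'\to F$ is a map of sheaves whose kernel is a lattice $L$, and $P''$
maps to its cokernel. Pulling back, we get an extension of $P''$ by $P'/L$ in
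$\Sh(k)$ which is isomorphic to $F$ in $\bSh(k)$. Since $\Ext^2(P'',L)=0$, it
comes from an extension of $P''$ by $P'$. A multiple of this class is given by
an extension of the integral \'etale sheaves. That extension is a $P'$-torsor
over $P''$ with a group law, hence an algebraic group. It is semi-abelian if
$P'$ and $P''$ are.
\pfend

\pf (Theorem \ref{rank})
By Theorem \ref{main}c), it suffices to check that $R\Gamma(X,-)$ is
finite-dimensional on the generators. For lattices this is Lemma \ref{lat}.
For coherent sheaves it follows from properness over $\Z$, and over a finite
field they vanish. For $Rg_*\G_m$ we obtain $\O(Y)^\times_\Q$ and
$\Pic(Y)_\Q$. Both the unit group and the Picard group of a regular scheme $Y$
of finite type over $\Z$ are finitely generated; see \cite{kahn}.
\pfend

\section{The torus and the unipotent part}

We first evaluate \eqref{bar} for $G=\G_m$. For a lattice or a coherent sheaf
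$M$ we have $H^*(B\G_m,M)=H^*(X,M)$, by Lemma \ref{lat} and because $\G_m$ is
diagonalizable. The same holds for an abelian variety at a closed point. For
$Y$ regular and connected,
$R\Gamma(Y\times\G_m^n,\G_m)=R\Gamma(Y,\G_m)\oplus\Q^n$, and the cosimplicial
group $n\mapsto\Q^n$ has cohomology $\Q$ in degree one. Therefore
\begin{equation}\label{table}
\RHom(\G_m,M)=\begin{cases}
0&\text{for the three kinds of sheaves just listed,}\\
\Q&\text{for $M=Rg_*\G_m$, with $Y$ regular and connected.}
\end{cases}
\end{equation}
Over an algebraically closed field it follows that $\RHom(\G_m,F)$ is
concentrated in degree $0$ for $F\in\cA_0(X)$.

\medskip

\pf (Theorem \ref{affine})
a) For a complex $M$, let $NM$ be the fibre of
$R\Gamma(X[t],M)\to R\Gamma(X,M)$ at $t=0$. The two affine lines containing
$\G_m$, and evaluation on the section $t$, give a natural map
$$R\Gamma(X,M)\oplus NM\oplus NM\oplus\RHom(\G_m,M)\to
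R\Gamma(X[t,t^{-1}],M).$$
By \eqref{table}, it is an isomorphism for the generators of Theorem
\ref{main}c), and $\RHom(\G_m,M)$ is finite-dimensional for them. Both facts
therefore hold for $M=\G_m$.

In characteristic $p$ we have $NM=0$ for all generators, so $NH^i(X)$ is
torsion. For $\ell\ne p$, multiplication by $\ell$ is bijective on $NH^i(X)$,
because cohomology with coefficients in $\mu_\ell$ is homotopy invariant.

b) By \eqref{bar} we have
$\RHom_{\bar X}(\G_m,\G_m)=\RHom_{\bar k}(\G_m,Rf_*\G_m)$. By Theorem
\ref{field} and \eqref{table}, the complex $\RHom_{\bar k}(\G_m,R^if_*\G_m)$
is $\Hom_{\bar k}(\G_m,T^i_X)_\Q$ placed in degree $0$. So the hypercohomology
spectral sequence degenerates, and gives the first isomorphism. Similarly,
$NM$ vanishes for lattices and semi-abelian varieties, and it is concentrated
in degree $0$ for $\G_a$. This gives the second isomorphism.

c) By a), $\Ext^i_X(\G_m,\G_m)_\Q$ is the cokernel of
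$$H^i(X[t],\G_m)_\Q\oplus H^i(X[t^{-1}],\G_m)_\Q\to H^i(X[t,t^{-1}],\G_m)_\Q.$$
We use three properties of the motivic cohomology of schemes over a field
\cite[Thm.\ 1.1]{em}. Weight zero is cdh cohomology of $\Z$. The map
$R\Gamma_{\rm Nis}(-,\G_m)[-1]\to\Z(1)$ is an isomorphism in degrees at most
$3$. The projective bundle formula holds. Rationally, Nisnevich and \'etale
cohomology agree, as do cdh and eh cohomology. So for $i\le2$ we can replace
$H^i(-,\G_m)_\Q$ by $H^{i+1}(-,\Q(1))$. By the Mayer--Vietoris sequence, the
cokernel is then the kernel of the restriction of
$$H^{i+2}(\P^1_X,\Q(1))=H^{i+2}(X,\Q(1))\oplus H^i_\eh(X,\Q)$$
to the two affine lines. This kernel is the second summand.

Now let $i\ge3$. Put $q=x_1\cdots x_{i+1}$, and let $X\subseteq\P^{i+1}_\C$ be
the hypersurface
$$\Phi=x_0\,q+x_1^{i+2}+\dots+x_{i+1}^{i+2}=0.$$
We have $\partial_0\Phi=q$ and $x_j\partial_j\Phi=x_0q+(i+2)x_j^{i+2}$ for
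$j\ge1$. So $o=[1:0:\dots:0]$ is the only singular point, and $X$ is normal.

The group $H^i_\eh(X,\Q)$ is the weight zero part $W_0H^i(X(\C),\Q)$; see
\cite{bps}. Projection from $o$ identifies $X\setminus\{q=0\}$ with $\G_m^i$.
The complement is a projective cone with vertex $o$. Removing $o$ from it
leaves a line bundle, so the cone has no cohomology of weight zero in positive
degrees. Hence
$$H^i_\eh(X,\Q)=W_0H^i_c(\G_m^i,\Q)=\Q.$$

On the other hand, let $h:Y\to X$ be a resolution which is an isomorphism
outside $o$, and $F=R^1h_*\G_m$. Apply Proposition \ref{newton} to the ideal
$I$ of $o$. The sheaves $F_{I^n}$ lie in $\cA_0(X)$ by \eqref{push}, hence so
does $F$. The triangle $\G_m\to Rh_*\G_m\to F[-1]$ and \eqref{table} give a
triangle
$$\RHom_X(\G_m,\G_m)_\Q\to\Q\to\Hom(\G_m,F)[-1].$$
Therefore $\Ext^j_X(\G_m,\G_m)_\Q=0$ for all $j\ge3$.
\pfend

\end{document}
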